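# Tate's theorem on average over $\mathbb P^n$ and pointwise over curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wong proved a positive lower bound for the average of $\hat h_{E_t}(P_t)/h(t)$ in a family of elliptic curves over $\mathbb P^n_{\mathbb Q}$, and conjectured that the average tends to $\hat h_E(P)$. We prove this conjecture, with a second-order term, for all polarized dynamical systems over all number fields. In fact $\hat h_f(P)h(t)-\hat h_{f_t}(P_t)$ has a bounded exponential moment and a limiting distribution. Over a curve, we prove that $\hat h_{f_t}(P_t)$ is always a Weil height up to a bounded error. This answers a question of Call and Silverman.

## 1. Introduction

Let $k$ be a number field. Let $S$ be either $\mathbb P^n_k$ or a smooth projective geometrically integral curve over $k$, and put $K=k(S)$. A *polarized dynamical system* over $K$ is a projective variety $V/K$ with an endomorphism $f$ and an ample line bundle $L$ such that $f^*L\cong L^{\otimes d}$, where $d\ge2$. For an abelian variety with $L$ symmetric and $f=[2]$, the associated canonical height is the Néron–Tate height.

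Fix $P\in V(K)$, and let $\hat h_f(P)$ be its canonical height over $K$. Throughout, $U\subset S$ is any sufficiently small nonempty open set, so that all the data specialize at each $t\in U(\bar k)$. We write $h=\log H$ for the absolute Weil height on projective space.

### Previous results

**Higher-dimensional bases.** For a non-split elliptic curve over $\mathbb Q(T_1,\dots,T_n)$ and non-torsion $P$, Wong [W1, Theorem 1] proved that the lower limit of the average of $\hat h_{E_t}(P_t)/h(t)$ is at least a positive constant depending only on the discriminant. He also showed that the quotient is bounded [W1, Theorem 4], and conjectured that its average tends to $\hat h_E(P)$ [W1, Conjecture 2]. In [W2] he proved a geometric analogue for restriction to hypersurfaces, and noted that even convergence of the average was open for $n\ge2$. I know of no later progress on the conjecture.

**Curves.** Silverman [Si] proved for abelian varieties, and Call and Silverman [CS] in general, that $\hat h_{f_t}(P_t)=\hat h_f(P)h_S(t)+o(h_S(t))$, where $h_S$ is a height of degree one. For elliptic curves, Tate [Ta] proved that $\hat h_{E_t}(P_t)=h_D(t)+O(1)$ for a suitable $\mathbb Q$-divisor $D$. Call and Silverman asked whether such an estimate holds in general [CS, remark after Theorem 4.1].

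The known cases include abelian varieties (see [Ca]), polynomials [I1], and "totally Fatou" points for maps of $\mathbb P^1$ [DM]. The best general error terms I know are Ingram's [I2]: $O(h_S^{2/3})$, and $O(h^{1/2})$ when $S=\mathbb P^1$.

### New results

For $S=\mathbb P^n$, put
$$\delta(t)=\hat h_f(P)h(t)-\hat h_{f_t}(P_t).$$
Let $\mathbf E_B$ and $\mathbf P_B$ denote average and proportion over
$$U(B)=\{t\in U(k):1<H(t)\le B\},$$
where $B$ is always taken large. For a place $v$ of $k$, let $\mu_v$ be the image on $\mathbb P^n(k_v)$ of the normalized Haar measure on $\{x\in k_v^{n+1}:\max|x_i|_v\le1\}$. Put $n_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$.

**Theorem A.** *Let $S=\mathbb P^n_k$ with $n\ge1$. There are constants $c,C>0$ with the following properties.*

1. *$\delta(t)\ge-C$ for all $t\in U(\bar k)$.*
2. *$\mathbf E_B\,e^{c|\delta|}\le C$ for all large $B$.*
3. *As $B\to\infty$, $\delta$ converges in distribution, and with all moments, to $\sum_v n_vu_v(t_v)$. Here the $t_v$ are independent with laws $\mu_v$, the functions $u_v$ are defined in §3, and the series converges absolutely almost surely and in $L^1$.*
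4. *With $\kappa=\sum_vn_v\int u_v\,d\mu_v$,*
$$\mathbf E_B\,\frac{\hat h_{f_t}(P_t)}{h(t)}=\hat h_f(P)-\frac{\kappa+o(1)}{\log B}.$$

**Corollary B.** *Wong's conjecture is true. His average equals $\hat h_E(P)-(\kappa+o(1))/\log B$.*

The next corollary treats all sections simultaneously. In particular, it moves the infimum over $P$ in Wong's theorem inside the average.

**Corollary C.** *Let $V$ be an abelian variety over $k(\mathbb P^n)$, with $L$ symmetric and ample. Let $\Gamma\subset V(K)$ be a finitely generated subgroup of positive rank such that $\hat h$ is positive definite on $\Gamma\otimes\mathbb R$. There are a function $W\ge0$ and a constant $c>0$ such that $\mathbf E_Be^{cW}=O(1)$ and*
$$|\hat h_{V_t}(P_t)-\hat h(P)h(t)|\le W(t)\,\hat h(P)\qquad\text{for all }P\in\Gamma.$$
*Consequently, with $P$ running over the non-torsion points of $\Gamma$,*
$$\lim_{B\to\infty}\mathbf E_B\inf_P\frac{\hat h_{V_t}(P_t)}{h(t)}=\min_P\hat h(P)>0.$$

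By the Lang–Néron theorem, this applies to $\Gamma=E(K)$ for every non-split elliptic curve of positive rank.

For $n\ge2$ the function $\delta$ can be unbounded (§5). Over a curve, no averaging is needed.

**Theorem D.** *Let $S$ be a curve. There is an $\mathbb R$-divisor $D$ on $S_{\bar k}$, of degree $\hat h_f(P)$, such that*
$$\hat h_{f_t}(P_t)=h_D(t)+O(1)\qquad(t\in U(\bar k)).$$
*In particular, $\hat h_{f_t}(P_t)=\hat h_f(P)h(t)+O(1)$ when $S=\mathbb P^1$.*

*Moreover, after a finite extension of $k$, the local components $u_v$ of $h_D(t)-\hat h_{f_t}(P_t)$, defined in §7, extend continuously to $S(\mathbb C_v)$ and satisfy $\sum_vn_v\sup|u_v|<\infty$.*

We do not claim that $D$ has rational coefficients. The continuity statement was known for polynomials [FG] and for totally Fatou points [DM]. It can fail for families with transcendental coefficients [DO].

**Method.** For Theorem A, we bound $\delta$ by a geometrically weighted series of logarithms of gcds. We estimate these by the geometric sieve of Ekedahl [Ek] and Poonen [Po], made uniform in the degree. Limit laws for the gcd of a fixed set of polynomials appear in [KM]. The main new ingredient for Theorem D is a Harnack-type inequality, Lemma 5.

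## 2. Conventions

Absolute values extend the standard ones on $\mathbb Q$. The field $\mathbb C_v$ is the completion of $\bar k_v$, and $\|\cdot\|_v$ is the maximum norm. For functions $g_v$ on $U(\mathbb C_v)$ and a point $t$ over a finite extension $k'/k$, write
$$\sum\nolimits_v^* g_v(t)=\frac1{[k':k]}\sum_vn_v\sum_{\iota\in\operatorname{Hom}_k(k',\mathbb C_v)}g_v(\iota t).$$
Constants may depend on $k$, $U$, the family and the section. They never depend on $m$, $t$ or $B$.

We use Fakhruddin's theorem [Fa, §2]: over an infinite field, some power $L^{\otimes j}$ embeds $V$ in a projective space $\mathbb P^N$ in such a way that $f$ extends to a degree $d$ endomorphism of $\mathbb P^N$. This multiplies the canonical heights by $j$, on the generic fibre and on the fibres over a small enough $U$. So, as in [I2], **we assume $V=\mathbb P^N$ and $L=\mathcal O(1)$** in proving Theorems A and D.

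We also use Tate's telescoping sum. If $|a_0|\le\rho$ and $|a_{m+1}-da_m|\le\rho$ for all $m$, then $a=\lim d^{-m}a_m$ exists, and
$$|a_m-d^ma|\le\rho,\qquad |a|\le2\rho.\tag{1}$$

## 3. Local decomposition over $\mathbb P^n$

Let $x=(x_0,\dots,x_n)$. Represent $f$ by a vector $F(x,X)$ of bihomogeneous polynomials over $k$ of a common bidegree, having degree $d$ in $X$. Represent $P$ by a vector $A_0(x)$ of forms of equal degree with no common factor.

By the Nullstellensatz there are a nonzero form $R\in k[x]$, an integer $\ell$, and bihomogeneous polynomials $J_{ij}$ such that
$$R(x)X_j^\ell=\sum_iJ_{ij}(x,X)F_i(x,X)\qquad(0\le j\le N).\tag{2}$$
Replacing $R$ by a multiple, assume that $r=\deg R\ge1$ and that some nonzero coordinate of $A_0$ divides $R$. We take $U\subset\{R\ne0\}$.

Choose auxiliary coordinates $(y,z)=(y_1,\dots,y_n,z)$, obtained from $x$ by an element of $\mathrm{GL}_{n+1}(\mathbb Z)$, in which $z^r$ occurs in $R$. Rescale $R$ to be monic in $z$.

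Fix a finite set $\mathcal G$ of representatives of the divisors of $R$ up to scalars. Define vectors $A_m$ of forms with no common factor by
$$F(x,A_m)=G_mA_{m+1},\qquad G_m\in\mathcal G.$$
This is possible because, by (2), the gcd of the coordinates of $F(x,A_m)$ divides $R$. The degree $e_m$ of $A_m$ is the height of $f^m(P)$ over $K$. Hence $d^{-m}e_m\to\hat h_f(P)$.

Fix integral ideals representing the ideal classes of $k$. Let $\Sigma$ be a finite set of places containing their prime factors and the archimedean places. Enlarge $\Sigma$ so that, outside it, $F$, $J_{ij}$ and $A_0$ have integral coefficients, and $R$ and all $G\in\mathcal G$ have Gauss norm $1$. By Gauss's lemma, every $A_m$ has coefficients in the ring $\mathcal O_\Sigma$ of $\Sigma$-integers.

For $t=[x]\in U(\mathbb C_v)$, put
$$u_{m,v}(t)=\log\frac{\|x\|_v^{e_m}}{\|A_m(x)\|_v},\qquad \rho_v(t)=\log\frac{\|x\|_v^r}{|R(x)|_v}+c_v,$$
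where $c_v=0$ for $v\notin\Sigma$ and $c_v$ is a large constant for $v\in\Sigma$.

If $\|x\|_v=1$, each of
$$\|F(x,X)\|_v/\|X\|_v^d,\qquad |G_m(x)|_v,\qquad\|A_0(x)\|_v$$
lies between $|R(x)|_v$ and $1$, up to constant factors which equal $1$ outside $\Sigma$. For the first this follows from (2), and for the others from the divisibility conditions on $R$. Therefore
$$|u_{0,v}|\le\rho_v,\qquad|u_{m+1,v}-du_{m,v}|\le\rho_v.\tag{3}$$
By (1), the limit
$$u_v=\lim_{m\to\infty}d^{-m}u_{m,v}$$
exists, is continuous on $U(\mathbb C_v)$, and satisfies $|u_v|\le2\rho_v$.

We have $\sum_v^*u_{m,v}(t)=e_mh(t)-h(f_t^m(P_t))$. For fixed $t$, only a finite set of places, independent of $m$, contributes. Dividing by $d^m$ and taking the limit gives
$$\delta(t)=\sum\nolimits_v^*u_v(t).\tag{4}$$

**Lemma 1.** *For $v\notin\Sigma$,*
$$0\le u_v\le\sum_{m\ge0}d^{-m}\min(u_{m,v},\rho_v).$$

*Proof.* Integrality gives $u_{m,v}\ge0$. Write
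$$u_v=u_{0,v}+\sum_{m\ge1}d^{-m}(u_{m,v}-du_{m-1,v}).$$
Each difference is at most $u_{m,v}$, and by (3) it is at most $\rho_v$. Also $u_{0,v}\le\rho_v$. ∎

**Lemma 2.** *For $v\in\Sigma$ and all $x\in\mathbb C_v^{n+1}$, we have $\|A_m(x)\|_v\le e^{Cd^m}\|x\|_v^{e_m}$.*

*Proof.* Choose $M_0\ge1$ in $|\mathbb C_v^*|$ so large that $|R(y,z)|_v\ge1$ when $\|y\|_v\le1$ and $|z|_v=M_0$. The estimates (3) hold wherever $R\ne0$, and $\rho_v$ is bounded on this set. So $\|A_m\|_v\le e^{Cd^m}$ there, by (1). The maximum principle in $z$ extends the bound to $|z|_v\le M_0$. Conclude by homogeneity, using $e_m\ll d^m$. ∎

Thus $u_v\ge-C$ for $v\in\Sigma$, and $u_v\ge0$ otherwise. With (4), this proves Theorem A(1).

## 4. The sieve

Put $Y=B^{[k:\mathbb Q]}$ and
$$\mathcal B=\{z\in\mathcal O_k:|z|_v\le C_1B\text{ for all }v\mid\infty\},$$
so that $\#\mathcal B\asymp Y$.

If $C_1$ is large enough, every $t\in\mathbb P^n(k)$ with $H(t)\le B$ has a representative $x$ with
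$$(y,z)\in\mathcal B^{n+1},\qquad \|x\|_v=1\quad(v\notin\Sigma).$$
Indeed, first scale $x$ so that its coordinates generate one of the fixed ideals. Then balance the archimedean norms using Dirichlet's unit theorem. We fix such representatives.

Schanuel's theorem [Sc] says that the number of these $t$ is asymptotic to a positive constant times $Y^{n+1}$. A fixed hypersurface contains $O(Y^n)$ points of $\mathcal B^{n+1}$, so $\#U(B)$ has the same asymptotic. Hence the $\mathbf E_B$-average of a nonnegative function of $x$ is at most a constant times its average over $\mathcal B^{n+1}$. In averages over this box, points with $R=0$ contribute zero.

We need two packing estimates.

* **(P1)** A residue class modulo an ideal $\mathfrak a$ contains $O(1+Y/\mathrm N\mathfrak a)$ elements of $\mathcal B$.
* **(P2)** For $v\mid\infty$, a disc of radius $\varepsilon B$ in $\mathbb C_v$ contains $O((\varepsilon+B^{-1})Y)$ elements of $\mathcal B$.

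Both follow by comparing volumes in $k\otimes\mathbb R$, since distinct elements of $\mathfrak a$ are at distance at least $(\mathrm N\mathfrak a)^{1/[k:\mathbb Q]}$ in the maximum norm.

**Lemma 3.** *For $v\in\Sigma$, there is $c>0$ with $\mathbf E_Be^{c\rho_v}\ll1$.*

*Proof.* Put $B_v=B$ if $v\mid\infty$, and $B_v=1$ otherwise. If $\rho_v(t)>\lambda\ge0$, then $|R(y,z)|_v\ll e^{-\lambda}B_v^r$. So $z$ is within $O(e^{-\lambda/r}B_v)$ of one of the $r$ roots of $R(y,\cdot)$. By (P1) or (P2),
$$\mathbf P_B(\rho_v>\lambda)\ll e^{-\lambda/r}+B^{-1}.$$
All the $\rho_w$ are nonnegative, and $\sum_wn_w\rho_w(t)=rh(t)+O(1)$. Hence the left side vanishes for $\lambda>C\log B$. It is therefore $O(e^{-c'\lambda})$ for all $\lambda\ge0$, with some $c'>0$. ∎

For $t\in U(k)$, define
$$\gamma_m(t)=\sum_{v\notin\Sigma}n_v\min(u_{m,v}(t),\rho_v(t)).$$
Let $\mathcal E_{m,\xi}$ be the event that some prime of norm greater than $\xi$ contributes a nonzero term to this sum.

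**Proposition 4.** *There are $c,C>0$ such that, for all $m\ge0$ and all large $B$,*
$$\mathbf E_B\exp\big(c\gamma_m/(m+1)^2\big)\le C.\tag{5}$$
*Moreover, for each fixed $m$,*
$$\lim_{\xi\to\infty}\limsup_{B\to\infty}\mathbf P_B(\mathcal E_{m,\xi})=0.\tag{6}$$

*Proof.* Put $M=3d^m$.

*Step 1: elimination.* Some linear combination $A$ of the coordinates of $A_m$, with coefficients in $\{0,\dots,r\}$, is coprime to $R$. Indeed, each irreducible factor of $R$ excludes a proper linear subspace of coefficient vectors, and $r$ hyperplanes cannot cover this grid.

Let $Q(y)$ be the determinant of multiplication by $A$ on the free $\mathcal O_\Sigma[y]$-module $\mathcal O_\Sigma[y,z]/(R)$. Counting roots with multiplicity,
$$Q(y)=\prod_{R(y,\zeta)=0}A(y,\zeta).$$
This is a nonzero form of degree $re_m\ll M$. By Cayley–Hamilton it lies in the ideal $(R,A)$ of $\mathcal O_\Sigma[y,z]$.

For $v\in\Sigma$ the roots satisfy $|\zeta|_v\ll\|y\|_v$, so Lemma 2 gives $|Q(y)|_v\le e^{CM}\|y\|_v^{re_m}$. By Cauchy's inequalities, the coefficients of $Q$ have absolute value at most $e^{CM}$ at these places. The product formula now gives two facts about primes outside $\Sigma$.

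* Only $O(M)$ of them divide every coefficient of $Q$. Call these *exceptional*.
* If $y\in\mathcal B^n$ and $Q(y)\ne0$, only $O(M)$ of them have norm greater than $Y$ and divide $Q(y)$.

For $(y,z)\in\mathcal B^{n+1}$ with $R(y,z)\ne0$, let $\mathfrak g$ be the prime-to-$\Sigma$ ideal of $\mathcal O_k$ that is the gcd of $R(y,z)$ and $Q(y)$ outside $\Sigma$. Since $\mathfrak g$ divides $R(y,z)$, we have $\mathrm N\mathfrak g\le Y^{C_2}$, with $C_2\ge1$ independent of $m$.

Since $Q\in(R,A)$, at the representative of $t$ we have $\gamma_m(t)\le\log\mathrm N\mathfrak g$, and every prime contributing to $\gamma_m(t)$ divides $\mathfrak g$.

*Step 2: large primes.* The proportion of $y\in\mathcal B^n$ with $Q(y)=0$ is $O(M/Y)$, by the Schwartz–Zippel bound. For any other $y$, there are $O(M)$ possible prime factors $\mathfrak p$ of $\mathfrak g$ with $\mathrm N\mathfrak p>Y$. Each confines $z$ to at most $r$ residue classes, hence to $O(1)$ values by (P1). So $\mathfrak g$ has a prime factor of norm greater than $Y$ for a proportion $O(M/Y)$ of the box.

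*Step 3: local densities.* For $\mathfrak a$ prime to $\Sigma$, let $\theta(\mathfrak a)$ be the proportion of points of $(\mathcal O_k/\mathfrak a)^{n+1}$ at which $R=Q=0$. This function is multiplicative. If $\mathrm N\mathfrak a\le Y$, then by (P1) the proportion of the box with $\mathfrak a\mid\mathfrak g$ is $O(\theta(\mathfrak a))$.

Writing $q=\mathrm N\mathfrak p$, we have
$$\theta(\mathfrak p^j)\le\theta(\mathfrak p)\le r/q,\qquad\theta(\mathfrak p^j)\le rq^{-j/r},$$
and
$$\theta(\mathfrak p)\ll M/q^2\quad\text{if $\mathfrak p$ is not exceptional.}$$
The first bound holds because $R$ is monic in $z$. For the second, $\operatorname{ord}_{\mathfrak p}R(y,z)\ge j$ forces $\operatorname{ord}_{\mathfrak p}(z-\zeta)\ge j/r$ for one of the $r$ roots $\zeta$. The third also uses the Schwartz–Zippel bound for $Q$ modulo $\mathfrak p$.

In particular $\sum_{\mathfrak p}\theta(\mathfrak p)$ converges, and
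$$\mathbf P_B(\mathcal E_{m,\xi})\ll\sum_{\mathrm N\mathfrak p>\xi}\theta(\mathfrak p)+M/Y.$$
This proves (6).

*Step 4: a small moment.* Put
$$\sigma=\frac1{8r\log M},\qquad\tau=4r\sigma<\frac12,$$
so that $M^\tau=e^{1/2}$. We bound the box average of $(\mathrm N\mathfrak g)^{\sigma/(2C_2)}$. This quantity is at most $Y$, so the points of Step 2 contribute $O(M)$.

At any other point, $\mathfrak g$ has a divisor $\mathfrak a$ with
$$(\mathrm N\mathfrak g)^{1/(2C_2)}\le\mathrm N\mathfrak a\le Y.$$
If $\mathrm N\mathfrak g\le Y$, take $\mathfrak a=\mathfrak g$. Otherwise there is a divisor with norm in $[Y^{1/2},Y]$: take a prime factor in this range if there is one, and if not, multiply prime factors until the norm first reaches $Y^{1/2}$.

These points therefore contribute
$$\ll\sum_{\mathrm N\mathfrak a\le Y}(\mathrm N\mathfrak a)^\sigma\theta(\mathfrak a)\le\exp\Big(\sum_{\mathfrak p}\sum_{j\ge1}q^{j\sigma}\theta(\mathfrak p^j)\Big).$$
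In the inner sum, the terms with $j>4r$ total at most $r\sum_{j>4r}q^{-j/(2r)}\ll q^{-2}$. The others total at most $4rq^\tau\theta(\mathfrak p)$.

At most $[k:\mathbb Q]$ primes have a given norm. Separating primes of norm at most $M$, larger non-exceptional primes, and larger exceptional primes, we obtain
$$\sum_{\mathfrak p}q^\tau\theta(\mathfrak p)\ll\sum_{q\le M}\frac1q+M\sum_{q>M}q^{\tau-2}+M\cdot M^{\tau-1}\ll\log M.$$
The box average is thus at most $M^C$. It follows that
$$\mathbf E_B\exp\big(c\gamma_m/(m+1)\big)\le e^{C(m+1)}.$$
Jensen's inequality for the concave function $s\mapsto s^{1/(m+1)}$ gives (5). ∎

## 5. Proofs of Theorem A and its corollaries

**Part (2).** Let $C_3=\sum_md^{-m}(m+1)^2$. Apply convexity of the exponential with the weights $d^{-m}(m+1)^2/C_3$. By (5),
$$\mathbf E_B\exp\Big(\frac c{C_3}\sum_md^{-m}\gamma_m\Big)\le C.$$
By Lemma 1,
$$\sum_vn_v|u_v|\le2\sum_{v\in\Sigma}n_v\rho_v+\sum_md^{-m}\gamma_m.$$
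Lemma 3 and Hölder's inequality give, for some $c'>0$,
$$\mathbf E_B\exp\Big(c'\sum_vn_v|u_v|\Big)\ll1.\tag{7}$$
With (4), this proves (2).

**Part (3).** We use the equidistribution form of Schanuel's theorem ([Pe]; see also [BBL, Proposition 3.4]). For each finite set $T$ of places, the points of $\mathbb P^n(k)$ of height at most $B$ equidistribute in $\prod_{v\in T}\mathbb P^n(k_v)$ with respect to $\prod_{v\in T}\mu_v$.

Let $T_\xi$ consist of $\Sigma$ and the primes of norm at most $\xi$. Each $u_v$ is continuous off a closed $\mu_v$-null set. Hence $\delta_\xi=\sum_{v\in T_\xi}n_vu_v$ converges in distribution to $\sum_{v\in T_\xi}n_vu_v(t_v)$.

The same holds with $|u_v|$ in place of $u_v$. So (7) and Fatou's lemma bound $\sum_{v\in T_\xi}n_v\int|u_v|\,d\mu_v$ independently of $\xi$. This proves the asserted convergence of the random series.

Fix $m_0$. Outside $\bigcup_{m\le m_0}\mathcal E_{m,\xi}$, Lemma 1 gives
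$$0\le\delta-\delta_\xi\le\sum_{m>m_0}d^{-m}\gamma_m.$$
By (5), $\mathbf E_B\gamma_m\ll(m+1)^2$. So (6) and Markov's inequality give, for each $\varepsilon>0$,
$$\limsup_{\xi\to\infty}\limsup_{B\to\infty}\mathbf P_B(|\delta-\delta_\xi|>\varepsilon)\ll\varepsilon^{-1}\sum_{m>m_0}d^{-m}(m+1)^2.$$
Letting $m_0\to\infty$ shows that the left side is zero. This proves convergence in distribution. By (2), every power of $\delta$ is uniformly integrable, so all moments converge. In particular, $\mathbf E_B\delta\to\kappa$.

**Part (4).** We must show that $\mathbf E_B[\delta\cdot(\log B)/h]\to\kappa$. By Northcott's theorem, $h$ has a positive lower bound on $U(B)$, independent of $B$. The event $h<\frac12\log B$ has probability $O(B^{-1})$. By Cauchy–Schwarz, it contributes $O(B^{-1/2}\log B)$.

On the complement, $(\log B)/h$ lies in $[1,2]$. It tends to $1$ in probability by Schanuel's theorem. Since $\mathbf E_B\delta^2\ll1$ and $\mathbf E_B\delta\to\kappa$, the claim follows. ∎

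**Proof of Corollary B.** Wong averages over those $\omega\in\mathbb Q^n$ with $1<H(\omega)\le B$ at which the discriminant is nonzero and $P_\omega$ is defined. For small $U$, this set consists of $U(B)$ and $O(B^n)$ further points. The quotient is bounded on these points by [W1, Theorem 4]. So his average differs from ours by $O(1/B)$. ∎

**Proof of Corollary C.** Let $P_1,\dots,P_g$ be a basis of $\Gamma$ modulo torsion. For fixed $t$, the map $P\mapsto\delta_P(t)$ is a quadratic form, determined by its values at the points $P_i+P_j$ with $i\le j$. Since $\hat h$ is positive definite, we may take $W=C\sum_{i\le j}|\delta_{P_i+P_j}|$. Theorem A(2) and Hölder's inequality give the exponential moment.

The infimum in the statement differs from $\min_P\hat h(P)$ by at most $(W/h)\min_P\hat h(P)$. Finally, $\mathbf E_B(W/h)\to0$, as in the proof of part (4). ∎

**Sharpness.** Take $E/\mathbb Q(T)$ and $P$ with $\hat h_E(P)>0$. For a prime $a$, pull this family back to $\mathbb P^n$ by $T=a\omega_1$, where $\omega_1=x_1/x_0$. The generic height is unchanged, and Tate's theorem gives
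$$\delta(\omega)=\hat h_E(P)\big(h(\omega)-h(a\omega_1)\big)+O(1),$$
uniformly in $a$. For a primitive integer vector $x$ with $x_0x_1\ne0$,
$$h(a\omega_1)\ge\log|ax_1|-\log\gcd(x_0,x_1)-\mathbf 1_{a\mid x_0}\log a.$$
Averaging gives $\kappa\le-\hat h_E(P)\log a+O(1)$, which is negative for large $a$. So the rate $1/\log B$ in Corollary B is optimal for every $n$.

If $n\ge2$, then $\delta=\hat h_E(P)h+O(1)$ on a general rational hyperplane $\omega_1=\text{constant}$. This hyperplane carries a proportion $\asymp1/B$ of the points. Hence $\delta$ is unbounded, and Theorem A(2) fails for $c>1/\hat h_E(P)$.

## 6. A Harnack-type inequality

The notation of §§3–5 is no longer in force. Fix a place $v$, let $\mathbb D=\{w\in\mathbb C_v:|w|<1\}$, and put $\lambda(w)=-\log|w|$.

**Lemma 5.** *Let $A_m:\mathbb D\to\mathbb C_v^{N+1}\setminus\{0\}$, for $m\ge0$, be given by convergent power series, and put $u_m=-\log\|A_m\|$. Suppose that a function $u$ on $\mathbb D\setminus\{0\}$ satisfies*
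$$|u_m(w)-d^mu(w)|\le b\lambda(w)+c,\qquad|u(w)|\le2(b\lambda(w)+c),\tag{8}$$
*where $b\ge1$ is an integer and $c\ge0$. Put $\beta=\liminf d^{-m}u_m(0)$.*

1. *We have $u_m\ge-3cd^m$ on $\mathbb D$.*
2. *If $\beta<\infty$, then $u(w)$ has a finite limit as $w\to0$.*
3. *If $v$ is nonarchimedean and $c=0$, then $0\le u\le C_0\beta$, where $C_0$ depends only on $b$ and $d$.*

*Proof.* By (8), $u_m(w)\ge-3d^m(b\lambda(w)+c)$. The maximum principle on circles with radius tending to $1$ gives part 1. From now on we may assume $\beta<\infty$.

For $\varepsilon<1$ in $|\mathbb C_v^*|$, put $I(\varepsilon)=\inf_{0<|w|\le\varepsilon}u(w)$. We claim that
$$\lim_{m\to\infty}d^{-m}\inf_{|w|\le\varepsilon}u_m(w)=I(\varepsilon).\tag{9}$$
By the maximum principle, the infimum on the left can be taken over $|w|=\varepsilon$, where $d^{-m}u_m\to u$ uniformly. So the limit exists and equals $\inf_{|w|=\varepsilon}u\ge I(\varepsilon)$. It is also at most $u(w)$ for each $0<|w|\le\varepsilon$. This proves (9).

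By (9), $I(\varepsilon)\le\beta$. Hence, as $\varepsilon\to0$, $I(\varepsilon)$ increases to a limit $I_0\in[-3c,\beta]$.

Fix $w_0\in\mathbb D\setminus\{0\}$, and put
$$\varepsilon=|w_0|,\qquad\lambda=\lambda(w_0),\qquad\eta=I_0-I(\varepsilon^{1/4})\ge0,\qquad a=b+1.$$
For rational $s\ge1/3$, let $E_s=\{w:|w-w_0|\le\varepsilon^s\}$. For part 3, $w_0$ is arbitrary. For part 2, we take $\varepsilon$ sufficiently small. In either case,
$$\{|w|\le\varepsilon\}\subset E_{2/3}\subset E_{1/3}\subset\{|w|\le\varepsilon^{1/4}\}.\tag{10}$$
Also $0\notin E_2$, and $b\lambda(w)+c\le a\lambda$ on $E_2$.

*Step 1: three circles.* Put $\phi_m(s)=\inf_{E_s}u_m$ and, for $s\ge2$, $\phi(s)=\inf_{E_s}u$. By (8),
$$|\phi_m(s)-d^m\phi(s)|\le a\lambda\qquad(s\ge2).\tag{11}$$
Each $\phi_m$ is concave. In the archimedean case this is Hadamard's three circles theorem. In the nonarchimedean case $\phi_m$ is a minimum of affine functions, by the Taylor expansion at $w_0$. So, for $s\ge2$,
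$$\phi_m(s)\le(3s-1)\phi_m(2/3)-(3s-2)\phi_m(1/3).$$
Divide by $d^m$, let $m\to\infty$, and use (9) and (10). This gives the first of the inequalities
$$\phi(s)\le I_0+(3s-2)\eta,\qquad\phi(2)\ge I_0-\eta.\tag{12}$$
The second follows directly from (10).

*Step 2: from a small disc to its centre.* Fix $s=2a+4$, and suppose that $m\ge0$ satisfies
$$3s\eta d^m\le\lambda.\tag{13}$$
By (11) and (12), $\phi_m(s)-\phi_m(2)\le(2a+1)\lambda$.

Let $\vartheta=2$ if $v$ is archimedean, and $\vartheta=1$ otherwise. The Schwarz lemma on $E_2$ gives, for $w\in E_s$,
$$\|A_m(w)-A_m(w_0)\|\le\vartheta\,\varepsilon^{s-2}e^{-\phi_m(2)}\le\vartheta\,\varepsilon\,e^{-\phi_m(s)}.$$
Recall that $e^{-\phi_m(s)}=\sup_{E_s}\|A_m\|$. In the nonarchimedean case it follows that $\|A_m(w_0)\|=e^{-\phi_m(s)}$. In the archimedean case,
$$\|A_m(w_0)\|\ge(1-2\varepsilon)e^{-\phi_m(s)}\ge\varepsilon e^{-\phi_m(s)}.$$
In both cases $u_m(w_0)\le\phi_m(s)+\lambda$. By (8), (11) and (12),
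$$u(w_0)\le I_0+3s\eta+(2a+1)\lambda d^{-m}.$$

*Step 3: choice of $m$.* Suppose that $3s\eta\le\lambda$. If $\eta>0$, take the largest $m$ satisfying (13), so that $\lambda d^{-m}<3sd\eta$. If $\eta=0$, let $m\to\infty$. Either way,
$$u(w_0)\le I_0+3s\big(1+(2a+1)d\big)\eta.\tag{14}$$

As $w_0\to0$, we have $\eta\to0$ and $\lambda\to\infty$, so (14) applies. Since also $u(w_0)\ge I(\varepsilon)$, we get $u(w_0)\to I_0$. This proves part 2.

In part 3 we have $u\ge0$ by part 1, so $0\le\eta\le I_0\le\beta$. If $3s\eta\le\lambda$, the required bound follows from (14). Otherwise (8) gives $u(w_0)\le2b\lambda\le6bs\beta$. ∎

## 7. Proof of Theorem D

The divisor and the local decomposition are set up as in [DM, §3].

**Lifts.** Choose a homogeneous lift $F$ of $f$ with coefficients in $K$, and a lift $a_0\in K^{N+1}$ of $P$ with one coordinate equal to $1$. By the Nullstellensatz,
$$X_j^\ell=\sum_iJ_{ij}F_i\tag{15}$$
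for some $\ell$ and homogeneous $J_{ij}\in K[X]$.

Let $Z=S\setminus U$. We may assume that $Z$ is nonempty and contains all poles of $a_0$ and of the coefficients of $F$ and $J_{ij}$. After enlarging $k$, we may assume $Z\subset S(k)$. The vectors $a_m=F^m(a_0)$ are regular and nowhere zero on $U$.

**Discs.** For each $z\in Z$ choose a uniformizer $\pi_z\in K$. For each place $v$ there are $\varpi_v\in k_v^*$ and pairwise disjoint neighbourhoods $\Omega_{z,v}\subset S(\mathbb C_v)$ of the points $z$, such that $w=\pi_z/\varpi_v$ is an analytic isomorphism $\Omega_{z,v}\to\mathbb D$. For almost all $v$, take $\varpi_v=1$ and the residue discs of a smooth model. For the remaining $v$, use the inverse function theorem.

Put $\lambda_{z,v}=-\log|w|_v$ on $\Omega_{z,v}$, and $\lambda_{z,v}=0$ elsewhere. At almost all $v$ this is the local height given by the model. The $\lambda_{z,v}$ form a Weil function for the divisor $[z]$, and $h_{[z]}=\sum_v^*\lambda_{z,v}$ is an associated Weil height. Put $\Lambda_v=\sum_z\lambda_{z,v}$.

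By Weil's decomposition theorem [La, Chapter 10], each function $g$ regular on $U$ satisfies $\log|g|_v\le b'\Lambda_v+c_v$. Here $b'$ is independent of $v$, and $c_v=0$ for almost all $v$. Apply this to the finitely many coefficients above, and use (15). We obtain an integer $b'\ge1$ and constants $c_v\ge0$, almost all zero, such that on $U(\mathbb C_v)$
$$0\le\log\|a_0\|_v\le b'\Lambda_v+c_v,\qquad\big|\log\|a_{m+1}\|_v-d\log\|a_m\|_v\big|\le b'\Lambda_v+c_v.$$

**The divisor.** Put $e_{m,z}=-\min_j\operatorname{ord}_z(a_{m,j})$. The same argument for the valuation $\operatorname{ord}_z$ gives, after enlarging $b'$,
$$0\le e_{0,z}\le b',\qquad|e_{m+1,z}-de_{m,z}|\le b'.$$
Define
$$D=\sum_{z\in Z}\Big(\lim_{m\to\infty}d^{-m}e_{m,z}\Big)[z].$$
Since $\sum_ze_{m,z}$ is the height of $f^m(P)$ over $K$, we have $\deg D=\hat h_f(P)$.

Put
$$u_{m,v}=\sum_ze_{m,z}\lambda_{z,v}-\log\|a_m\|_v,\qquad u_v=\lim_{m\to\infty}d^{-m}u_{m,v}.$$
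By (1), with $b=2b'$,
$$|u_{m,v}-d^mu_v|\le b\Lambda_v+c_v,\qquad|u_v|\le2(b\Lambda_v+c_v).\tag{16}$$
So $u_v$ is continuous on $U(\mathbb C_v)$. Exactly as in (4),
$$h_D(t)-\hat h_{f_t}(P_t)=\sum\nolimits_v^*u_v(t).\tag{17}$$

**Summing over places.** On $\Omega_{z,v}$ we have $u_{m,v}=-\log\|A_m(w)\|_v$, where $A_m=w^{e_{m,z}}a_m$ is analytic and nowhere zero on all of $\mathbb D$. By (16), Lemma 5 applies. Denote the corresponding $\beta$ by $\beta_{z,v}$.

At the centre of the disc,
$$A_m(0)=\varpi_v^{-e_{m,z}}\alpha_m,\qquad\alpha_m=(\pi_z^{e_{m,z}}a_m)(z)\in k^{N+1}\setminus\{0\}.$$
The vector $\alpha_m$ does not depend on $v$. Since its projective height is nonnegative,
$$\sum_vn_vu_{m,v}(z)=e_{m,z}\sum_vn_v\log|\varpi_v|_v-h([\alpha_m])\le Cd^m.$$
By Lemma 5(1), each number $d^{-m}u_{m,v}(z)+3c_v$ is nonnegative. Fatou's lemma, applied to the sum over $v$, gives
$$\sum_vn_v(\beta_{z,v}+3c_v)<\infty.\tag{18}$$

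In particular every $\beta_{z,v}$ is finite. By Lemma 5(2), each $u_v$ extends continuously across $Z$. It is then bounded near $Z$, and by (16) it is bounded elsewhere.

For almost all $v$, the place is nonarchimedean and $c_v=0$. For these $v$, (16) shows that $u_v=0$ outside the discs, and Lemma 5(3) gives
$$\sup|u_v|\le C_0\sum_{z\in Z}\beta_{z,v},$$
with $C_0$ independent of $v$. By (18), $\sum_vn_v\sup|u_v|<\infty$. This sum bounds the absolute value of (17) for every $t\in U(\bar k)$.

Finally, if $S=\mathbb P^1$, then $h_D=(\deg D)h+O(1)$. ∎
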